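# Nearly optimal explicit designs for sparse regression, and explicit Euclidean sections of ℓ₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, $n\times p$ sign matrices with a constant restricted eigenvalue at sparsity $k$ and only $n=k^{1+\varepsilon}\,\mathrm{polylog}\,p$ rows. A variant with $k\,\mathrm{polylog}\,p$ rows gives the $\ell_2/\ell_1$ guarantee of compressed sensing and attains the Kashin–Garnaev–Gluskin width bound up to logarithmic factors. For general $p$, earlier explicit constructions needed about $k^2$ rows. We also construct subspaces of $\ell_1^N$ of dimension $(1-o(1))N$ with distortion $(\log\log N)^{1+o(1)}$. The previous best bound was $(\log N)^{O(\log\log\log N)}$.

## 1. Introduction

The *robust spark* $\kappa_c$ of an $n\times p$ design $X$ is the least number of columns of $n^{-1/2}X$ that form a matrix with a singular value below $c$. It measures how large a sparse model can be while remaining stably identifiable. Lv [Lv] proved that $\kappa_c\gtrsim n/\log p$ with high probability for a class of random elliptical designs. For deterministic designs he proved limits on $p$, but gave no construction.

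The underlying question, a central one in sparse recovery, is whether one can write down a design that performs as well as a random one. Checking the standard conditions for a given design is NP-hard in general [DF]. We study the restricted eigenvalue inequality

$$
\frac1n\|Xx\|_2^2\ \ge\ \lambda\Big(\|x\|_2^2-\frac{\|x\|_1^2}{k}\Big)\qquad\text{for all }x\in\mathbb R^p, \tag{1}
$$

for designs whose columns have norm $\sqrt n$. Gaussian designs satisfy it with constant $\lambda$ and $k\asymp n/\log p$ [RWY]. It implies a robust spark of order $k$ and the standard $\ell_2$ error bounds for the Lasso and basis pursuit.

A closely related problem is to construct large subspaces $E\subseteq\mathbb R^N$ with small *distortion*

$$
\Delta(E)=\sup_{0\ne x\in E}\frac{\sqrt N\,\|x\|_2}{\|x\|_1}.
$$

Random subspaces of dimension $(1-\eta)N$ have distortion $O_\eta(1)$ [Ka]. Finding explicit ones is a long-standing problem; see [Sz, GLR] and, recently, [Bh].

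Throughout, *explicit* means computable deterministically in time polynomial in the dimensions. Subspaces are given as kernels of rational matrices. Logarithms are to base 2, and $C$ denotes an absolute constant whose value may change.

### Previous results

**Designs.** Incoherent matrices give (1) with $k\approx\sqrt n$; see for example [DeV]. Bourgain, Dilworth, Ford, Konyagin and Kutzarova [BDFKK] obtained the stronger restricted isometry property (RIP) with $k=n^{1/2+\varepsilon_0}$ for a tiny $\varepsilon_0$. Kümmerle and Mixon [KM] recently reached $k=n^{2/3-o(1)}$, with $p/n$ of logarithmic order.

These improvements require $p$ to be close to $n$. So does the method of [GLR], whose constants deteriorate polynomially in $p/n$. For $p\ge n^2$, I know of no earlier explicit construction satisfying (1) substantially beyond $k\approx\sqrt n$. Expander matrices do reach nearly linear sparsity, but their guarantees concern $\ell_1$ error and prediction error [BGIKS, dC]. They do not give (1).

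**Sections.** Guruswami, Lee and Razborov [GLR] obtained dimension $(1-\eta)N$ with distortion $(\eta^{-1}\log\log N)^{O(\log\log N)}$. For fixed $\eta$ this is $(\log N)^{O(\log\log\log N)}$. They reached $(\log N)^{O(1)}$ using $N^{1/\log\log N}$ random bits. Indyk [In] obtained distortion $1+o(1)$ in the smaller dimension $N/\exp(O((\log\log N)^2))$.

### New results

**Theorem 1.** Let $p\ge4$ and $2\le k\le p$ be integers.

(a) Fix $0<\varepsilon\le1$. For every $n\ge C_\varepsilon k^{1+\varepsilon}(\log p)^{20/\varepsilon}$ there is an explicit $X\in\{\pm1\}^{n\times p}$ satisfying (1) with $\lambda=\varepsilon/24$.

(b) For every $n\ge k(\log p)^C$ there is an explicit $X\in\{\pm1\}^{n\times p}$ satisfying (1) with $\lambda=(\log p)^{-C}$.

**Corollary 2.** Let $X$ be either of these matrices, let $A=n^{-1/2}X$, and let $1\le s\le k/32$.

1. *Robust spark.* Any set of at most $k/2$ columns of $A$ has least singular value at least $\sqrt{\lambda/2}$.
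2. *Basis pursuit.* Suppose $\|y-Ax\|_2\le\zeta$, and let $\hat x$ minimize $\|z\|_1$ subject to $\|y-Az\|_2\le\zeta$. If $\sigma_s(x)$ is the $\ell_1$ distance from $x$ to the $s$-sparse vectors, then
$$\|\hat x-x\|_2\le \sigma_s(x)/\sqrt s+4\zeta/\sqrt\lambda .$$
3. *Lasso.* Let $y=X\beta+\xi$, with $\beta$ $s$-sparse and $\xi\sim N(0,\sigma^2I)$. Let $\hat\beta$ minimize $\frac1{2n}\|y-Xb\|_2^2+\rho\|b\|_1$, where $\rho=4\sigma\sqrt{(\ln p)/n}$. With probability at least $1-2/p$,
$$\|\hat\beta-\beta\|_2\le 24\lambda^{-1}\sigma\sqrt{s(\ln p)/n}.$$

In particular, for large $n$ and $n\le p\le\exp(n^{\varepsilon^3/40})$, there are explicit sign designs with $\kappa_c\ge n^{1-\varepsilon}$ for $c=\sqrt\varepsilon/7$. This derandomizes Lv's bound up to a factor $n^\varepsilon$.

Part (b) also gives explicit subspaces of codimension at most $n$ on which $\|x\|_2\le(\log p)^C n^{-1/2}\|x\|_1$. By [GG], this is optimal up to the logarithmic factor. In proportional dimension we can do much better.

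**Theorem 3.** For all $N\ge16$ and $0<\eta<1$ there is an explicit subspace $E\subseteq\mathbb R^N$ with $\dim E\ge(1-\eta)N$ and

$$
\Delta(E)\le C\eta^{-C}(\log\log\log N)^C\,\log\log N .
$$

Two problems remain open. We do not prove the upper half of the RIP, which the applications above do not need. We also do not reach constant distortion.

### Method

For coordinates of rank about $t$ in order of magnitude, we hash into about $t$ buckets. Inside each bucket we use vectors of coherence about $\sqrt{t/k}$, which need dimension about $k/t$. Each scale therefore costs about $k$ rows.

Multiscale bucketing with noise reduction appears in the randomized sketch of [GSTV]. Extractors or expanders are combined with incoherent matrices in [In, GLR], which also use doubly exponential sequences of scales. In [GLR] each scale is compared with the next, so the losses multiply. Here every scale is compared directly with a global norm, so the losses add.

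For Theorem 3, a fourth-moment estimate in the spirit of Rudin's $\Lambda(4)$ sets [Ru] lets one partition handle a polynomially wide range of scales. The extractor seeds are made part of the coordinate set, so they do not multiply the number of constraints.

## 2. Published results used

**(T1) Expanders** [GUV]. Fix $0<\alpha\le1$. For $2\le t\le p$ there is an explicit map $\Gamma:[p]\times[D]\to[M]$ such that $|\Gamma(S\times[D])|\ge D|S|/2$ whenever $|S|\le t$. Here $D\le C_\alpha(\log p)^{2+2/\alpha}$ is a power of two and $M\le D^2t^{1+\alpha}$.

**(T2) Dispersers** [TUZ]. For powers of two $t\le p$ with $p\ge 4$, there is an explicit map $\Gamma:[p]\times[D]\to[M]$ such that $|\Gamma(S\times[D])|\ge M/2$ whenever $|S|\ge t$. Here $D\le(\log p)^C$ is a power of two and $M\ge t/(\log p)^C$. Necessarily $M\le2tD$.

**(T3) Strong extractors** [RRV]. There is an absolute constant $C_0$ with the following property. Let $0<\delta<1/2$ and $L=C_0\delta^{-2}$. Let $n,t,D$ be powers of two with $tL\le n$ and $\log D\ge C_0\log^4(\delta^{-1}\log n)$. Then there is an explicit map $\mathrm{Ext}:[n]\times[D]\to[t]$ for which $(s,\mathrm{Ext}(a,s))$ is within total variation $\delta$ of uniform whenever:

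- $a\in[n]$ is random and takes no value with probability above $1/(tL)$;
- $s\in[D]$ is uniform and independent of $a$.

For $t=1$ this conclusion holds trivially for every distribution of $a$.

**(T4) Character sums** [LN, Chapter 5]. If $\chi$, $\chi'$ and $\chi\chi'$ are nontrivial multiplicative characters of $\mathbb F_q$, then $|\sum_w\chi(w)\chi'(1-w)|=\sqrt q$. If $\psi$ has order $m>1$, and $f$ is a monic polynomial with $d$ distinct roots that is not an $m$th power, then $|\sum_b\psi(f(b))|\le(d-1)\sqrt q$ (Weil's bound).

## 3. Proof of Theorem 1

Call a list $\mathcal H$ of maps $[p]\to[M]$ a *$(t,\gamma)$-family* if

$$
\mathbb E_{h\in\mathcal H}|h(S)|\ge\gamma|S|\qquad\text{whenever }|S|\le t .
$$

**Lemma 4.** For every $1\le t\le k$ there is an explicit $(t,\gamma)$-family of exactly $D$ maps with $M\le Rt$. The parameters $D,R,\gamma$ do not depend on $t$, and may be chosen in either of two ways:

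(a) $\gamma=1/2$, $D\le C_\alpha(\log p)^{2+2/\alpha}$ and $R=D^2k^\alpha$, for any fixed $0<\alpha\le1$;

(b) $D,\ R,\ \gamma^{-1}\le(\log p)^C$.

*Proof.* View $\Gamma$ as the list of maps $\Gamma(\cdot,s)$. Then $\sum_s|\Gamma(S,s)|\ge|\Gamma(S\times[D])|$. Lists whose lengths are powers of two can be brought to a common length by repetition. So (a) follows from (T1), the case $t=1$ being trivial.

For (b), round $p$ up to a power of two. For each $i=0,\dots,\log p$, take the disperser (T2) with threshold $2^{\min(i,\lfloor\log t\rfloor)}$. Bring these lists to a common length independent of $t$, and concatenate them. All their ranges fit in a set of size $t(\log p)^C$. If $2^i\le|S|<2^{i+1}$ and $|S|\le t$, the $i$th list alone contributes at least $|S|/(4(\log p)^C)$ to $\sum_h|h(S)|$. The total length is polylogarithmic, which proves (b). ∎

**Incoherent vectors.** We use the construction of [AGHP]. Let $q$ be a power of two. Let $f_1,\dots,f_p$ be distinct polynomials over $\mathbb F_2$ of degree at most $\log p$, and set

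$$
w_a(u,v)=q^{-1}(-1)^{\operatorname{Tr}(vf_a(u))},\qquad (u,v)\in\mathbb F_q^2 .
$$

These are unit vectors. For $a\ne b$,

$$\langle w_a,w_b\rangle=\Pr_u[f_a(u)=f_b(u)]\in[0,(\log p)/q].$$

Thus coherence at most $\mu\le1$ is available in a dimension that is a power of two and is at most $C(\log p)^2/\mu^2$.

**The matrix.** Fix an integer $J\ge1$. Put $t_0=0$ and, for $1\le j\le J$,

$$
t_j=\lfloor k^{j/J}\rfloor,\qquad \mu_j=\frac{\gamma}{4J}\sqrt{\frac{k^{(j-1)/J}}{k}} .
$$

For each $j$ choose:

- a $(t_j,\gamma)$-family $\mathcal H_j$ from Lemma 4, with its range enlarged to a power of two $M_j\le2Rt_j$;
- the orthonormal Hadamard basis $u_1,\dots,u_{M_j}$ of $\mathbb R^{M_j}$;
- vectors $w^{(j)}_1,\dots,w^{(j)}_p$ as above, of coherence at most $\mu_j$.

For $h\in\mathcal H_j$, let $A_{j,h}$ be the matrix whose $a$th column is $u_{h(a)}\otimes w_a^{(j)}$. Its number of rows is a power of two, and is at most

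$$CRJ^2\gamma^{-2}(\log p)^2k^{1+1/J}.$$

Repeat rows and rescale so that all the $A_{j,h}$ have the same number of rows. This does not change their Gram matrices. Stack all $JD$ matrices and multiply by $(JD)^{-1/2}$. The result $A_0$ has

$$
n_0\le CDRJ^3\gamma^{-2}(\log p)^2k^{1+1/J} \tag{2}
$$

rows and entries $\pm n_0^{-1/2}$. Moreover,

$$J\|A_0x\|_2^2=\sum_j\mathbb E_{h\in\mathcal H_j}\|A_{j,h}x\|_2^2 .$$

**The lower bound.** Fix $x\in\mathbb R^p$, and write $U=\|x\|_2$ and $V=\|x\|_1/\sqrt k$. Order the coordinates by decreasing magnitude. Let $W_j$ be the set of coordinates with ranks in $(t_{j-1},t_j]$. Since $t_{j-1}+1\ge k^{(j-1)/J}$,

$$
|x_a|\le Uk^{-(j-1)/(2J)}\qquad(a\in W_j). \tag{3}
$$

Fix $h\in\mathcal H_j$. From each fibre of $h$ that meets $W_j$, select the first element of $W_j$ in that fibre. Let $P_h$ be the set of selected elements, and let $y_h$ be the restriction of $x$ to $P_h$.

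The columns of $A_{j,h}$ indexed by $P_h$ are orthonormal, so $\|A_{j,h}y_h\|_2=\|y_h\|_2$. Also,

$$
\langle A_{j,h}y_h,A_{j,h}x\rangle=\|y_h\|_2^2+\sum_{a\in P_h}\ \sum_{\substack{b\ne a\\h(b)=h(a)}}x_ax_b\langle w^{(j)}_a,w^{(j)}_b\rangle .
$$

Each $b$ occurs at most once in the double sum. By (3), that sum has absolute value at most

$$\mu_jUk^{-(j-1)/(2J)}\|x\|_1=\frac{\gamma UV}{4J}.$$

The left side is at most $\frac12\|y_h\|_2^2+\frac12\|A_{j,h}x\|_2^2$. Hence

$$
\|y_h\|_2^2\le\|A_{j,h}x\|_2^2+\frac{\gamma UV}{2J}. \tag{4}
$$

List $W_j$ in order as $a_1,\dots,a_m$, and interpret $x_{a_{m+1}}$ as $0$. Exactly $|h(\{a_1,\dots,a_i\})|$ of the first $i$ elements are selected. Summation by parts and the family property give

$$
\mathbb E_h\|y_h\|_2^2=\sum_{i=1}^m(x_{a_i}^2-x_{a_{i+1}}^2)\,\mathbb E_h|h(\{a_1,\dots,a_i\})|\ \ge\ \gamma\|x_{W_j}\|_2^2 .
$$

Let $T=\bigcup_jW_j$ be the set of the $k$ largest coordinates. Averaging (4) over $h$ and summing over $j$ gives

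$$
\|x_T\|_2^2\le\frac J\gamma\|A_0x\|_2^2+\frac{UV}2 .
$$

The remaining coordinates satisfy

$$\|x_{T^c}\|_2^2\le k^{-1}\|x_T\|_1\|x_{T^c}\|_1\le V^2/4.$$

Adding these bounds and using $UV/2\le(U^2+V^2)/4$, we obtain

$$
\frac J\gamma\|A_0x\|_2^2\ge\frac34U^2-\frac12V^2\ge\frac12(U^2-V^2).
$$

For $n\ge n_0$, form $X$ from $\lfloor n/n_0\rfloor$ copies of $\sqrt{n_0}A_0$, and fill the remaining rows with ones. Then $n^{-1}\|Xx\|_2^2\ge\frac12\|A_0x\|_2^2$. So (1) holds with $\lambda=\gamma/(4J)$.

For part (a), use Lemma 4(a) with $\alpha=\varepsilon/2$, and take $J=\lceil2/\varepsilon\rceil\le3/\varepsilon$. Then $\lambda\ge\varepsilon/24$, and (2) gives $n_0\le C_\varepsilon k^{1+\varepsilon}(\log p)^{8+12/\varepsilon}$. For part (b), use Lemma 4(b) and $J=\lceil\log k\rceil$. ∎

## 4. Consequences

*Proof of Corollary 2.* These deductions are standard [CRT, BRT]. Part 1 follows from (1) and $\|x\|_1^2\le|\operatorname{supp}x|\,\|x\|_2^2$.

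For part 2, let $d=\hat x-x$, and let $S$ index the $s$ largest entries of $x$. Minimality gives $\|d_{S^c}\|_1\le\|d_S\|_1+2\sigma_s(x)$. Also $\|Ad\|_2\le2\zeta$. By (1),

$$
\|d\|_2\le\frac{\|Ad\|_2}{\sqrt\lambda}+\frac{\|d\|_1}{\sqrt k}\le\frac{2\zeta}{\sqrt\lambda}+2\sqrt{\frac sk}\,\|d\|_2+\frac{2\sigma_s(x)}{\sqrt k}.
$$

Rearranging, with $k\ge16s$, proves the claim.

For part 3, let $d=\hat\beta-\beta$ and $S=\operatorname{supp}\beta$. A Gaussian union bound gives $\|X^T\xi/n\|_\infty\le\rho/2$ with probability at least $1-2/p$. On this event, minimality gives

$$\|Ad\|_2^2\le3\rho\|d_S\|_1-\rho\|d_{S^c}\|_1 .$$

Hence $\|d\|_1\le4\sqrt s\|d\|_2$. Now (1) yields $\frac\lambda2\|d\|_2^2\le3\rho\sqrt s\|d\|_2$, which is the claim. ∎

**Corollary 5.** For $N\ge4$ and $0<\eta<1$ there is an explicit subspace of $\mathbb R^N$ with codimension at most $\eta N$ and distortion at most $\eta^{-1/2}(\log N)^C$.

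*Proof.* Take $p=N$, $n=\lfloor\eta N\rfloor$ and $k=\lfloor n/(\log N)^C\rfloor$, with $C$ as in Theorem 1(b). If $k\ge2$, the kernel of $X$ has distortion at most $\sqrt{N/k}$ by (1). Otherwise $\eta N\le3(\log N)^C$, and $\mathbb R^N$ itself, whose distortion is $\sqrt N$, will do. ∎

## 5. A subspace from character sums

Call $F\subseteq\mathbb R^B$ *$(\ell,r,Q)$-flat* if

$$
\|y_S\|_2\le QB^{1/2-1/r}\|y\|_r\qquad\text{for all }y\in F\text{ and }|S|\le\ell .
$$

A subspace of distortion at most $K$ is $(B,1,K)$-flat.

**Lemma 6.** For integers $H\ge2$ and $B\ge6H^5$ there is an explicit $(B^{1/5},4/3,3\sqrt H)$-flat subspace of $\mathbb R^B$ with codimension at most $4B/H$.

*Proof.* Choose a prime $q\in[B/H,2B/H]$. Then $q\ge6H^3$ and $q^{1/4}\ge B^{1/5}$. Let $\psi$ be a multiplicative character of $\mathbb F_q$ of order $q-1$, with $\psi(0)=0$. Put

$$\Omega=\{i+2Hi^2:1\le i\le H\}.$$

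A sum of two elements of $\Omega$ is less than $q-1$. It determines $i+i'$ by reduction modulo $2H$, and then it determines $i^2+i'^2$. So for elements of $\Omega$,

$$
\alpha_1+\alpha_2\equiv\alpha_3+\alpha_4\pmod{q-1}\quad\Longrightarrow\quad\{\alpha_1,\alpha_2\}=\{\alpha_3,\alpha_4\}. \tag{5}
$$

**The Gram matrix.** For $(\alpha,a)\in\Omega\times\mathbb F_q$, define $v_{\alpha,a}\in\mathbb C^q$ by $v_{\alpha,a}(u)=q^{-1/2}\psi^\alpha(u-a)$. Let $G$ be the Gram matrix of these vectors. For $a\ne b$, substituting $u=a+(b-a)w$ gives

$$
G_{(\omega,b),(\alpha,a)}=\frac{\tau_{\alpha\omega}}q\,\psi^{\alpha-\omega}(b-a),\qquad \tau_{\alpha\omega}=\sum_{w\ne0,1}\psi^\alpha(w)\psi^{-\omega}(w-1).
$$

Here $\tau_{\alpha\alpha}=-1$, and $|\tau_{\alpha\omega}|=\sqrt q$ for $\alpha\ne\omega$ by (T4). For $a=b$, the entry is $1-1/q$ if $\alpha=\omega$, and is $0$ otherwise.

Thus $G=I+G_0+G_1$. The matrix $G_0$ equals $-1/q$ on the blocks $\alpha=\omega$ and vanishes elsewhere. The matrix $G_1$ is given by the displayed formula on the blocks $\alpha\ne\omega$ and vanishes elsewhere.

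**The fourth moment.** Let $z$ have at most $q^{1/4}$ nonzero entries, and fix $\omega$. Then

$$
(G_1z)_{\omega,b}=\sum_{\alpha\ne\omega,\ a}c_{\alpha,a}\psi^{\alpha-\omega}(b-a),\qquad|c_{\alpha,a}|=|z_{\alpha,a}|/\sqrt q .
$$

Expand $\sum_b|(G_1z)_{\omega,b}|^4$. A quadruple $(\alpha_i,a_i)_{i\le4}$ contributes its coefficient times $\sum_b\psi(f(b))$, where $f(b)=\prod_i(b-a_i)^{e_i}$. The exponent $e_i\in[1,q-2]$ is the residue modulo $q-1$ of $\alpha_i-\omega$ for $i=1,2$, and of $\omega-\alpha_i$ for $i=3,4$.

Suppose $f$ is a $(q-1)$th power. Then every root has multiplicity divisible by $q-1$, so no $a_i$ differs from all the others. There are three cases.

- If all four $a_i$ agree, (5) gives $\{\alpha_1,\alpha_2\}=\{\alpha_3,\alpha_4\}$.
- If $a_1=a_2\ne a_3=a_4$, then $\alpha_1+\alpha_2\equiv2\omega$. By (5) this forces $\alpha_1=\omega$, which is excluded.
- Otherwise, up to exchanging the indices 3 and 4, we have $a_1=a_3\ne a_2=a_4$. Then $\alpha_1=\alpha_3$ and $\alpha_2=\alpha_4$.

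So in every such quadruple the last two pairs are a permutation of the first two. These quadruples contribute at most $2q\|c\|_2^4$. By Weil's bound, all the others contribute at most $3\sqrt q\|c\|_1^4\le3q\|c\|_2^4$. Summing over $\omega$ gives

$$\|G_1z\|_4^4\le5(H/q)\|z\|_2^4 .$$

Also $\|G_0z\|_4^4\le Hq(\|z\|_1/q)^4\le(H/q)\|z\|_2^4$. Since $q\ge B/H$ and $5^{1/4}+1<5/2$,

$$
\|(G-I)z\|_4\le\tfrac52\sqrt H\,B^{-1/4}\|z\|_2 . \tag{6}
$$

**The subspace.** Let $\Phi$ consist of any $B$ of the $Hq$ columns $v_{\alpha,a}$. Round their real and imaginary parts to rationals, obtaining $\tilde\Phi$ with $\|\Phi-\tilde\Phi\|_{\mathrm{op}}\le B^{-2}$. Put $F=\{y\in\mathbb R^B:\tilde\Phi y=0\}$. Its codimension is at most $2q\le4B/H$.

For $y\in F$ and $|S|\le B^{1/5}$, Hölder's inequality and (6) give

$$
\|y_S\|_2^2\le|\langle\Phi y_S,\Phi y\rangle|+\|(G-I)y_S\|_4\|y\|_{4/3}\le\Big(B^{-3/2}+\tfrac52\sqrt H B^{-1/4}\Big)\|y_S\|_2\|y\|_{4/3}.
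$$

Here we used $\|\Phi\|_{\mathrm{op}}\le\sqrt B$ and $\|\Phi y\|_2\le B^{-2}\|y\|_{4/3}$. The bracket is at most $3\sqrt HB^{-1/4}$. ∎

## 6. Proof of Theorem 3

In this section $|x|_r=(N^{-1}\sum_i|x_i|^r)^{1/r}$ denotes the normalized norm on $\mathbb R^N$.

### 6.1 Controlling one range of scales

Let $N=nD$, where $n$ and $D$ are powers of two. View $x\in\mathbb R^N$ as an array $(x_{a,s})_{a\in[n],s\in[D]}$. Fix a subspace $E_0\subseteq\mathbb R^D$ with $\Delta(E_0)\le K$. Put

$$\delta=\frac1{12K^2},\qquad L=C_0\delta^{-2},$$

and assume that $D$ is large enough for (T3). Define

$$
z_a^2=\mathbb E_s\,x_{a,s}^2,\qquad m(W)=\frac1n\sum_{a\in W}z_a^2\quad(W\subseteq[n]).
$$

Let $B$ be a power of two with $L\le B\le n$, and let $F\subseteq\mathbb R^B$ be a subspace. Take the extractor (T3) with $t=n/B$. It partitions the coordinates into $N/B$ *buckets*, some possibly empty:

$$
\mathcal B_{s,b}=\{(a,s):\mathrm{Ext}(a,s)=b\}.
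$$

Cut each bucket into pieces of size $B$ and at most one smaller piece. There are at most $2N/B$ pieces in total. Let $\mathcal V(F)$ consist of the $x$ whose restriction to every piece, padded with zeros to length $B$, lies in $F$. Then

$$
\operatorname{codim}\mathcal V(F)\le\frac{2N}B\operatorname{codim}F. \tag{7}
$$

**Lemma 7.** Suppose $F$ is $(\ell,r,Q)$-flat, with $1\le r\le2$. Let $x\in\mathcal V(F)$ have all its rows $(x_{a,s})_s$ in $E_0$. Let $W\subseteq[n]$, and assume that either $\ell=B$ or $|W|\le\delta\ell n/B$. Then

$$
m(W)\le\frac LB\max_{a\in W}z_a^2+\delta^{-3}Q^2|x|_r^2 .
$$

If $B=n$, the first term may be omitted.

*Proof.* Assume $m(W)>0$, and define a probability distribution on $W$ by $\pi(a)=z_a^2/(n\,m(W))$. If $B<n$ and $\max\pi>1/(tL)$, then $m(W)<(L/B)\max_Wz_a^2$, and we are done. In all remaining cases the conclusion of (T3) holds for $a\sim\pi$.

Call a bucket *bad* if at least one of the following holds:

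- the sum of $|x_{a,s}|^r$ over it exceeds $B|x|_r^r/\delta$;
- $\ell<B$ and it contains more than $\ell$ pairs $(a,s)$ with $a\in W$.

Over a uniformly random bucket, the sum in the first condition has mean $B|x|_r^r$. The count in the second has mean $|W|B/n$. By Markov's inequality, at most a fraction $2\delta$ of the buckets are bad.

Let $\varphi_a$ be the fraction of $s$ for which $(a,s)$ lies in a bad bucket. The extractor property gives $\sum_a\pi(a)\varphi_a\le3\delta$. Put

$$g_a=\mathbb E_s\big[x_{a,s}^2\,\mathbf 1\{(a,s)\text{ lies in a good bucket}\}\big].$$

Row $a$ lies in $E_0$, so Cauchy–Schwarz gives

$$
z_a/K\le\mathbb E_s|x_{a,s}|\le\sqrt{g_a}+z_a\sqrt{\varphi_a}.
$$

Squaring and using $1/(2K^2)=6\delta$, we get $g_a\ge z_a^2(6\delta-\varphi_a)$. Therefore

$$
\frac1n\sum_{a\in W}g_a\ge3\delta\,m(W). \tag{8}
$$

Now apply flatness to each piece of a good bucket $\mathcal B$. Since $r\le2$, the squared $\ell_r$ norms of the pieces sum to at most $\|x_{\mathcal B}\|_r^2$. Hence

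$$
\sum_{(a,s)\in\mathcal B,\ a\in W}x_{a,s}^2\le Q^2B^{1-2/r}\|x_{\mathcal B}\|_r^2\le Q^2B\,\delta^{-2}|x|_r^2 .
$$

Sum over the at most $N/B$ good buckets and divide by $N$. This bounds the left side of (8) by $Q^2\delta^{-2}|x|_r^2$, which proves the lemma. ∎

### 6.2 Combining the ranges

**Proposition 8.** Let $N$ be a power of two exceeding a suitable absolute constant, and let $D=2^{\lfloor(\log\log N)^5\rfloor}$. Let $0<\eta<1$. Suppose we are given $E_0\subseteq\mathbb R^D$ with codimension at most $\eta D/8$, and an integer $K\ge\Delta(E_0)$. Then one can construct in polynomial time a subspace $E\subseteq\mathbb R^N$ with codimension at most $\eta N$ and

$$\Delta(E)\le C(K/\eta)^C\log\log N .$$

*Proof.* If $K/\eta>\log N$, use Corollary 5. So assume $K\le\log N$ and $\eta^{-1}\le\log N$.

Put $n=N/D$, define $\delta$ and $L$ as in §6.1, and let $\theta=(\log N)^{-8}$. The quantities $\delta^{-1}$, $L$ and $\theta^{-1}$ are bounded by fixed powers of $\log N$. In contrast, $D$ eventually exceeds every fixed power of $\log N$. The seed length required by (T3) is $O((\log\log N)^4)$, so §6.1 applies. Also $D<n$.

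**Construction.** Define powers of two by

$$
B_0=D,\qquad\log B_j=\min\{\log n,\ \lfloor\tfrac98\log B_{j-1}\rfloor\},
$$

stopping at $B_J=n$. Then $1\le J\le C\log\log N$. Let $H=\lceil16J/\eta\rceil$, so that $6H^5\le D$.

Set $F_0=E_0$. For $1\le j\le J$, let $F_j\subseteq\mathbb R^{B_j}$ be given by Lemma 6. Define

$$
E=\{x:\text{every row of }x\text{ lies in }E_0\}\ \cap\ \bigcap_{j=0}^J\mathcal V(F_j).
$$

By (7),

$$\operatorname{codim}E\le\frac{\eta N}8+\frac{\eta N}4+\frac{8JN}H\le\eta N .$$

**Distortion.** Let $x\in E$ with $|x|_2=1$, so that $\mathbb E_az_a^2=1$. Put $u_j=\theta B_j/L$ for $j<J$, and $u_J=\infty$. Partition $[n]$ into

$$
W_0=\{a:z_a^2\le u_0\},\qquad W_j=\{a:u_{j-1}<z_a^2\le u_j\}\quad(1\le j\le J).
$$

Write $m_j=m(W_j)$. Then $\sum_jm_j=1$.

The space $F_0$ is $(B_0,1,K)$-flat, so Lemma 7 gives

$$
m_0\le\theta+\delta^{-3}K^2|x|_1^2. \tag{9}
$$

For $j\ge1$, Markov's inequality gives $|W_j|\le n/u_{j-1}$. Since $D^{1/10}\ge L/(\delta\theta)$, we also have

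$$B_j^{4/5}\le B_{j-1}^{9/10}\le\delta u_{j-1}.$$

Thus $|W_j|\le\delta B_j^{1/5}n/B_j$, and Lemma 7 applies to $F_j$. It gives

$$
m_j\le\theta+9H\delta^{-3}|x|_{4/3}^2\qquad(1\le j\le J). \tag{10}
$$

For $j=J$ we used the case $B=n$ of the lemma.

The rows outside $W_0$ contain at most a fraction $1/u_0$ of the coordinates. By Hölder's inequality, $|x|_{4/3}\le\sqrt{m_0}+u_0^{-1/4}$. Since $u_0^{-1/2}\le\theta$,

$$|x|_{4/3}^2\le2(m_0+\theta).$$

Insert this into (10), sum over $j$, and use (9):

$$
1\le19JH\delta^{-3}(m_0+\theta)\le38JH\delta^{-3}\theta+19JH\delta^{-6}K^2|x|_1^2 .
$$

The first term on the right is $O((\log\log N)^2/\log N)$, so it is at most $1/2$. Therefore

$$|x|_1^{-2}\le38JH\delta^{-6}K^2\le CK^{14}J^2/\eta .$$

That is, $\Delta(E)\le CK^7\eta^{-1/2}\log\log N$. ∎

### 6.3 Conclusion

We apply Proposition 8 twice.

First take $E_0$ from Corollary 5, with $\eta/8$ in place of $\eta$. Since $\log D\le(\log\log N)^5$, we obtain explicit subspaces of codimension at most $\eta N$ and distortion at most $(C\eta^{-1}\log\log N)^C$. This holds for every $\eta$ and every sufficiently large power of two $N$.

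Next take $E_0$ from this new family, in dimension $D$ and with $\eta/8$ in place of $\eta$. Since $\log\log D\le5\log\log\log N$, we may take $K\le(C\eta^{-1}\log\log\log N)^C$. Proposition 8 now gives the bound of Theorem 3 for all sufficiently large powers of two.

For general large $N$, let $N'\in[N,2N)$ be a power of two. Construct $E'\subseteq\mathbb R^{N'}$ with parameter $\eta/2$, and put $E=E'\cap\mathbb R^N$. Its codimension in $\mathbb R^N$ is at most $\eta N$, and $\Delta(E)\le\Delta(E')$. For bounded $N$, take $E=\mathbb R^N$. ∎

Choosing $\eta=1/\log\log\log N$ gives dimension $(1-o(1))N$ and distortion $(\log\log N)^{1+o(1)}$.

## References

[AGHP] N. Alon, O. Goldreich, J. Håstad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. *Random Structures Algorithms* 3 (1992).

[BDFKK] J. Bourgain, S. Dilworth, K. Ford, S. Konyagin, D. Kutzarova. Explicit constructions of RIP matrices and related problems. *Duke Math. J.* 159 (2011).

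[BGIKS] R. Berinde, A. Gilbert, P. Indyk, H. Karloff, M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. Allerton Conference, 2008.

[Bh] V. Bhattiprolu. Inapproximability of $\ell_1\to\ell_2$ subspace distortion. arXiv:2611.22531 (2026).

[BRT] P. Bickel, Y. Ritov, A. Tsybakov. Simultaneous analysis of Lasso and Dantzig selector. *Ann. Statist.* 37 (2009).

[CRT] E. Candès, J. Romberg, T. Tao. Stable signal recovery from incomplete and inaccurate measurements. *Comm. Pure Appl. Math.* 59 (2006).

[dC] Y. de Castro. Optimal designs for Lasso and Dantzig selector using expander codes. *IEEE Trans. Inform. Theory* 60 (2014).

[DeV] R. DeVore. Deterministic constructions of compressed sensing matrices. *J. Complexity* 23 (2007).

[DF] E. Dobriban, J. Fan. Regularity properties for sparse regression. *Commun. Math. Stat.* 4 (2016).

[GG] A. Garnaev, E. Gluskin. The widths of a Euclidean ball. *Dokl. Akad. Nauk SSSR* 277 (1984).

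[GLR] V. Guruswami, J. Lee, A. Razborov. Almost Euclidean subspaces of $\ell_1^N$ via expander codes. *Combinatorica* 30 (2010); arXiv:0709.0887.

[GSTV] A. Gilbert, M. Strauss, J. Tropp, R. Vershynin. One sketch for all: fast algorithms for compressed sensing. STOC 2007.

[GUV] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM* 56 (2009).

[In] P. Indyk. Uncertainty principles, extractors, and explicit embeddings of $\ell_2$ into $\ell_1$. STOC 2007.

[Ka] B. Kashin. The widths of certain finite-dimensional sets and classes of smooth functions. *Izv. Akad. Nauk SSSR Ser. Mat.* 41 (1977).

[KM] C. Kümmerle, D. Mixon. Explicit restricted isometries with $k=m^{2/3-o(1)}$. arXiv:2611.14475 (2026).

[LN] R. Lidl, H. Niederreiter. *Finite Fields*, 2nd ed. Cambridge University Press, 1997.

[Lv] J. Lv. Impacts of high dimensionality in finite samples. *Ann. Statist.* 41 (2013), 2236–2262.

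[RRV] R. Raz, O. Reingold, S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. *J. Comput. System Sci.* 65 (2002).

[Ru] W. Rudin. Trigonometric series with gaps. *J. Math. Mech.* 9 (1960).

[RWY] G. Raskutti, M. Wainwright, B. Yu. Restricted eigenvalue properties for correlated Gaussian designs. *J. Mach. Learn. Res.* 11 (2010).

[Sz] S. Szarek. Convexity, complexity, and high dimensions. Proceedings of the ICM, 2006.

[TUZ] A. Ta-Shma, C. Umans, D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. *Combinatorica* 27 (2007).
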